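\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools,microtype}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\cV}{\mathcal V}
\newcommand{\cU}{\mathcal U}
\newcommand{\sL}{\mathsf L}
\newcommand{\sH}{\mathsf H}
\newcommand{\se}{\mathsf e}
\newcommand{\sff}{\mathsf f}
\newcommand{\sh}{\mathsf h}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\DeclareMathOperator{\Hom}{Hom}
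\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Newt}{Newt}
\DeclareMathOperator{\tr}{tr}

\title[Interior cohomology and common triangular bases]
{Interior Cohomology and Common Triangular Bases\\ for Quantum Cluster Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
To every skew-symmetric quantum seed we attach a family of pointed series whose coefficients are Poincar\'e polynomials of the interior cohomology of framed quiver moduli. The construction needs neither a potential nor a reddening sequence. The family commutes with mutation, contains the cluster monomials, is triangular in every seed, and has nonnegative Laurent coefficients and structure constants. Its members are Laurent polynomials whenever the quiver has a Jacobi-finite potential. Under reddening it is the common triangular basis of Fei and Liu, which is therefore positive.

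We deduce that each element of this basis has the Newton polytope of the theta function with the same label. Hence the regular elements span the upper cluster algebra for every choice of polynomial frozen variables, and the spanning hypothesis in the theorems of Fei and Liu on upper global bases can be dropped. These two results extend to skew-symmetrizable matrices with a reddening sequence and a good unfolding.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
Let $\cU$ be a quantum upper cluster algebra whose exchange matrix admits a reddening sequence. Fei and Liu proved that $\cU$ has a \emph{common triangular basis} $\{L_m\}$ \cite[Theorems~1.1 and~2.8]{FL}. They obtain it from a recursion that enforces bar invariance. What do the resulting coefficients count? For a skew-symmetric matrix we show that they are Betti numbers attached to moduli spaces of framed quiver representations. These spaces exist for every quiver, so they give a triangular family with no reddening hypothesis. Their geometry proves positivity, and it solves the spanning problem on which many results of \cite{FL} depend.

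Nakajima constructed positive bases of bipartite cluster algebras from perverse sheaves on graded quiver varieties \cite{Nak}, and Kimura and Qin extended the construction to acyclic quivers \cite{KQ}. Li used these varieties to bound the supports of the basis elements in the bipartite case \cite{Li}. Qin introduced common triangular bases and proved their positivity for many seeds of symmetric Lie type \cite{Qin17,Qin24}; see also \cite{KKKO}. Qin and Shen compare them with the band bases of surfaces \cite{QS}. In each case the seed comes with its own geometry or category. For arbitrary quivers, Davison proved positivity of quantum cluster monomials \cite{Dav}, and Davison and Mandel proved it for quantum theta functions \cite{DM}. The theta basis differs from the triangular basis already for the Kronecker quiver. We know of no earlier positivity theorem for the triangular basis of a general quiver.

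Now keep a set $P$ of frozen variables polynomial. Fei and Liu identify the regular $L_m$ with an upper global basis under the assumption that they span the smaller algebra $\cU_P$. They prove spanning when each frozen column in $P$ lies in the closure of a $g$-vector fan, and they show that in general it is equivalent to the equality of the frozen orders of $L_m$ and of the theta function $\vartheta_m$ \cite[Propositions~3.2 and~3.5]{FL}. Fei had conjectured that $L_m$ and $\vartheta_m$ have the same Newton polytope \cite[Conjecture~6.11]{FeiT}. For the theta basis itself, spanning follows from the valuative independence theorem of Cheung, Magee, Mandel and Muller \cite{CMMM}.

\subsection{The triangular family of a quiver}
Given a mutable degree $g$, adjoin a vertex $\infty$ to the quiver, with $[-g_i]_+$ arrows $\infty\to i$ and $[g_i]_+$ arrows $i\to\infty$. Let $\cM(r)$ parametrize the representations of dimension $(1,r)$ generated at $\infty$. We impose no relations, so $\cM(r)$ is smooth but usually not compact. The coefficient of our series $\sL_m$ at displacement $r$ is the centered Poincar\'e polynomial of the \emph{interior cohomology}
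\[ \operatorname{im}\bigl(H_c^*(\cM(r))\to H^*(\cM(r))\bigr). \]
Theorem~\ref{T:main} states that the $\sL_m$ commute with mutation, are triangular in every seed, and have nonnegative structure constants. Those that are Laurent polynomials form a basis of an algebra lying between the cluster algebra and $\cU$. All of them are Laurent polynomials if the quiver has a Jacobi-finite potential, as happens for closed surfaces with one puncture \cite{Lad}. Under reddening $\sL_m=L_m$.

\subsection{Newton polytopes and spanning}
The sum over $r$ of the interior cohomology groups is a simple module for an algebra of Hecke operators. This module is determined by any one of its extremal weights. It follows that vertices cannot cancel in a linear combination of the $\sL_m$. Under reddening we obtain
\[ \Newt(L_m)=\Newt(\vartheta_m), \]
and the regular $L_m$ span $\cU_P$ for every $P$ (Theorem~\ref{T:span}). By taking traces of a diagram automorphism we prove the same for skew-symmetrizable matrices with a good unfolding. These include all matrices obtained from one vertex by triangular extensions and mutations, in particular all acyclic ones.

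The results have three limits. Spanning remains open for skew-symmetrizable matrices without a good unfolding. Fei's conjecture also identifies the two polytopes with the generic Newton polytope, and we do not prove that part. Finally, without reddening the $\sL_m$ need not span $\cU$, even when all of them belong to it (Example~\ref{E:markov}).

\subsection{Sources of the method}
Our product formula follows the restriction functors of Lusztig \cite{Lus} and Varagnolo--Vasserot \cite{VV}, as used in \cite{Nak,KQ}. The decomposition theorem was applied along Luna strata of quiver moduli by Meinhardt and Reineke \cite{MR}. The Hecke relations are those of a shifted quiver Yangian with all parameters zero; compare \cite{LY}. Gaiotto, Grygoryev and Li proposed that the spherical shuffle algebra of a quiver, which involves no potential, governs framed BPS states \cite{GGL}. Manschot, Pioline and Sen conjectured mutation invariance for their closely related Coulomb branch formula \cite{MPS}. The trace function in Section~\ref{S:mutation} is the cubic term of the premutation in \cite{DWZ}. Folding by traces is due to Lusztig \cite{Lus}, and the goodness condition is Fei's \cite{FeiR}.

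\section{Construction from framed quivers}\label{S:construction}

We recall how pointed series multiply and mutate, and then define the series attached to a quiver. Varieties and sheaves are taken over $\C$.

\subsection{Pointed series}
We keep the row conventions of \cite[\S1]{FL}. Let $V$ be the vertex set, $U$ the mutable set, $E$ the $U\times V$ exchange matrix and $B=(b_{ij})$ its mutable part. Fix a positive integral matrix $D=\operatorname{diag}(d_i)$ with $BD$ skew-symmetric, and an integral skew form $\Lambda$ with $E\Lambda=-(D\mid0)$. The rows of $E$ are then independent. Put $R=\Z[v^{\pm1}]$ and $u=v^{-1}$. The torus of a seed has product $X^mX^{m'}=v^{\Lambda(m,m')}X^{m+m'}$, and $\cU$ is the intersection of the tori of all seeds. For a set $P$ of frozen vertices, $\cU_P$ consists of the elements whose exponents are nonnegative at $P$. We call these elements \emph{regular}.

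The mutable parts of $m,m',m''\in\Z^V$ are written $g,g',g''$. A \emph{localized cluster monomial} is a monomial $X^m$ with $g\ge0$ in some seed. A series $\sum_{r\in\N^U}c(r)X^{m-rE}$ with coefficients in $R$ is \emph{pointed} at $m$ if $c(0)=1$. It is \emph{bar invariant} if each $c(r)$ is fixed by $v\mapsto u$. For series pointed at $m',m''$ put $[z'z'']=v^{-\Lambda(m',m'')}z'z''$. With $\langle g,r\rangle=gDr^{\mathsf T}$, the terms of displacements $r',r''$ contribute to this product with the factor
\begin{equation}\label{E:twist}
v^{\langle r'B,r''\rangle-\langle g',r''\rangle+\langle g'',r'\rangle}.
\end{equation}

Let $t^*=\mu_kt$, and let $m^*$ be the tropical image of $m$. Thus $m^*_k=-m_k$ and $m^*_j=m_j+[E_{kj}]_+m_k-E_{kj}[m_k]_+$ for $j\ne k$. For $\nu\in\N^U$ with $\nu_k=0$, the \emph{line} of a pointed series at $\nu$ is $\sum_jc(\nu+je_k)x^j$. Set
\begin{equation}\label{E:pq}
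p=[-g_k]_++\sum_i\nu_i[b_{ik}]_+,\qquad q=[g_k]_++\sum_i\nu_i[-b_{ik}]_+,
\end{equation}
and let $\Pi_l(x)=\sum_j\qb ljx^j$, with symmetric quantum binomials in $v^{d_k}$. By \cite[Lemma~2.1]{FL}, mutation acts on each line separately. A pointed Laurent polynomial is Laurent in $t^*$ precisely when every line is divisible by its $\Pi_{[p-q]_+}$. If displacements in $t^*$ are measured from $m^*$, the action is
\begin{equation}\label{E:line}
x^i\,\Pi_{[p-q]_+}(x)\longmapsto x^{\min(p,q)-i}\,\Pi_{[q-p]_+}(x)\qquad(0\le i\le\min(p,q)).
\end{equation}
Series pointed at $m$ in $t$ and at $m^*$ in $t^*$ \emph{correspond} if each line of the first is a combination of the left sides of \eqref{E:line}, and the matching line of the second is its image. Then one has finite support if and only if the other does, and in that case they are the same element of the skew field.

Suppose $B$ admits a reddening sequence. For each $N\in\N^U$ there is then a localized cluster monomial $I_N$ pointed at $(-N,0)$. By \cite[Theorems~1.1 and~2.8, Proposition~2.7]{FL}, $\cU$ has an $R$-basis $\{L_m\}$ which is independent of the seed and contains the localized cluster monomials. Each $L_m$ is bar invariant and pointed at $m$, and
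\begin{equation}\label{E:triangular}
[X^{m'}L_{m''}]\in L_{m'+m''}+\sum_{s\ne0}u\Z[u]\,L_{m'+m''-sE}\qquad(g'\ge0).
\end{equation}

Call a linear form on $\mathbb R^V$ \emph{generic} if its coordinates are linearly independent over $\Q$. A family $\{z_m\}$ of Laurent polynomials \emph{has distinct vertices} if, for each generic $w$, the $w$-least exponents of its members are pairwise different and have coefficients $\pm1$. Every finite sum then satisfies
\begin{equation}\label{E:hull}
\Newt\Bigl(\sum c_mz_m\Bigr)=\operatorname{conv}\bigcup_{c_m\ne0}\Newt(z_m).
\end{equation}
Indeed, a vertex of the right side minimizes a generic form and so occurs in exactly one summand.

\subsection{Interior cohomology}
For a constructible complex $K$ on a variety with a base point $o$, let $H_!(K)$ be the graded image of $H^*(i_o^!K)\to H^*(i_o^*K)$. Write $\chi(K)=\sum_nv^n\dim H^n_!(K)$. The functor $H_!$ is additive and takes external products to tensor products. It is unchanged by direct image along a finite map for which the base point is the only preimage of the base point. On a simple perverse sheaf it vanishes, unless the sheaf is the skyscraper $\delta_o$.

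Let $Y$ be smooth and equidimensional, and let $\pi:Y\to X$ be a projective map to an affine variety. Assume that $\pi$ is equivariant for $\C^*$-actions which contract $X$ to $o$. For $K=\pi_*\C_Y[\dim Y]$, the contraction identifies $H^*(i_o^!K)$ and $H^*(i_o^*K)$ with $H_c^*(Y)$ and $H^*(Y)$, shifted by $\dim Y$. Hence $H_!(K)$ is the interior cohomology of $Y$ in the \emph{centered grading}. We denote it by $H_!(Y)$ and its Poincar\'e polynomial by $\chi(Y)$. By the decomposition theorem, $H_!(Y)$ is the multiplicity space of $\delta_o$ in $K$. By relative hard Lefschetz, $\chi(Y)$ is a sum of quantum integers $[n]_v$ with $n\ge1$ \cite[6.2.5 and 6.2.10]{BBD}.

Let $Q$ be a quiver on $U$ without loops, having $n_{ij}$ arrows $i\to j$, with $b_{ij}=n_{ij}-n_{ji}$. We allow $2$-cycles. A \emph{framing} of degree $g$ is a pair $a,c\in\N^U$ with $c-a=g$. It adds a vertex $\infty$, together with $a_i$ arrows $\infty\to i$ and $c_i$ arrows $i\to\infty$. A representation $M$ of the framed quiver with $M_\infty=\C$ is \emph{stable} if $M_\infty$ generates it. The stable representations of dimension $(1,r)$ have a smooth moduli space $\cM(r)$. It has a projective map $\pi$ to the affine quotient $\cX(r)$, whose points are the semisimple representations and whose functions are generated by traces of cycles \cite{King,LP}. Scaling all arrows contracts $\cX(r)$ to the zero representation $o$. For each seed define
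\[ \ell_g(r)=\chi(\cM(r)),\qquad \sL_m=\sum_{r\in\N^U}\ell_g(r)X^{m-rE}. \]

\begin{theorem}\label{T:main}
Let $B$ be any skew-symmetric integer matrix and let $D=I$.
\begin{enumerate}
\item The polynomial $\ell_g(r)$ depends only on $B,g,r$ and is a sum of positive quantum integers. The series $\sL_m$ is pointed and bar invariant, and it equals $X^m$ when $g\ge0$.
\item The series $\sL_m$ in $t$ and $\sL_{m^*}$ in $\mu_kt$ correspond.
\item In every seed,
\[ [\sL_{m'}\sL_{m''}]=\sL_{m'+m''}+\sum_{s\ne0}\gamma_s\,\sL_{m'+m''-sE},\qquad\gamma_s\in\N[v^{\pm1}]. \]
If $g'\ge0$ or $g''\le0$, then $\gamma_s\in u\N[u]$ for all $s\ne0$.
\item The $\sL_m$ with finite support form an $R$-basis of a subalgebra of $\cU$. This basis is independent of the seed, contains all localized cluster monomials, and has distinct vertices.
\item If $Q$ has a potential with finite-dimensional completed Jacobian algebra, every $\sL_m$ has finite support. If $B$ admits a reddening sequence, then $\sL_m=L_m$ for all $m$.
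\end{enumerate}
\end{theorem}

Any other symmetrizer of a skew-symmetric matrix is constant on connected components, and on each component it replaces $v$ by a power of $v$ \cite[Corollary~2.6]{FL}. Thus under reddening the $L_m$ have nonnegative coefficients and structure constants for every compatible quantization. For cluster monomials, parts (1) and (4) recover Davison's theorem \cite{Dav}.

We take $B$ skew-symmetric and $D=I$ until Section~\ref{S:span}. The proof of the theorem is completed in Section~\ref{S:finite}. Potentials enter only through the following comparison.

\begin{lemma}\label{L:vanishing}
Let $\pi:Y\to X$ be as above, and let $f$ be a regular function on $X$ with $f(o)=0$.
\begin{enumerate}
\item If $H_!(Y)\ne0$, then $f\pi$ has a critical point in $\pi^{-1}(o)$.
\item Suppose the critical locus $Y_0$ of $f\pi$ is smooth, equidimensional and $\C^*$-stable, and that $f\pi$ vanishes on it. Suppose the Hessian on its normal bundle is nondegenerate and has an isotropic subbundle of half rank. Then $H_!(Y)$ embeds in $H_!(Y_0)$ as a graded space.
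\end{enumerate}
\end{lemma}
\begin{proof}
Normalize the vanishing cycle functor $\phi$ to preserve perverse sheaves. It commutes with proper direct image and fixes $\delta_o$. Hence $H_!(Y)\otimes\delta_o$ is a direct summand of $\pi_*\phi_{f\pi}\C_Y[\dim Y]$. Vanishing cycles are supported on the critical locus, which gives (1). In (2), the Morse lemma with parameters shows that $\phi_{f\pi}\C_Y[\dim Y]$ is the orientation system of the vanishing sphere on $Y_0$, shifted by $\dim Y_0$. The isotropic subbundle trivializes this system. Now apply $H_!$.
\end{proof}

\section{Hecke operators and extremal weights}\label{S:hecke}

Adding a $2$-cycle to the framed quiver changes $\cM(r)$ considerably. To see that its interior cohomology stays the same, we describe the latter by operators whose relations involve only $B$ and $g$, up to signs. The same relations control the vertices of the Newton polytope.

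\subsection{The relations}
Let $\cV_i$ be the tautological bundle with fibre $M_i$, and put
\[ \cV_i^{\rm in}=\mathcal O^{a_i}\oplus\bigoplus_j\cV_j^{\,n_{ji}},\qquad \cV_i^{\rm out}=\mathcal O^{c_i}\oplus\bigoplus_j\cV_j^{\,n_{ij}}. \]
On $\cM(r)$ the class $\cV_i^{\rm out}-\cV_i^{\rm in}$ has rank $(g-rB)_i$. Stability makes $\cV_i^{\rm in}\to\cV_i$ surjective, and we call its kernel $\mathcal K_i$. A \emph{tautological class} is a polynomial $F(\cV)$ in the components of the Chern characters of the $\cV_j$. Write $F(\cV\pm ze_i)$ for the result of adding or removing a Chern root $z$ of $\cV_i$. For a bundle $\mathcal W$ with Chern roots $w_n$ put $\mathcal W(z)=\prod(z-w_n)$. The symbol $\Res$ takes the coefficient of $z^{-1}$ in the expansion at infinity.

Let $\mathcal H_i$ be the variety of pairs $(M,\lambda)$, where $M\in\cM(r+e_i)$ and $\lambda\subset M_i$ is a line killed by all arrows leaving $i$. It has maps $\alpha(M,\lambda)=M$ and $\beta(M,\lambda)=M/\lambda$. There is no loop at $i$, and the arrows leaving $i$ are free coordinates. So $\mathcal H_i$ is the transverse zero locus in $\mathbb P(\cV_i)$ of a section of $\Hom(\lambda,\cV_i^{\rm out})$. The map $\beta$ is the bundle of hyperplanes in $\mathcal K_i$, with quotient line $\lambda$, since $M_i$ is the quotient of $M_i^{\rm in}$ by such a hyperplane. Put $z=c_1(\lambda)$. For $k\ge0$, integration along projective bundles gives
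\begin{align*}
\se_{i,k}F&:=\pm\alpha_*(z^k\beta^*F)=\Res\,z^k\,\frac{\cV_i^{\rm out}(z)}{\cV_i(z)}\,F(\cV-ze_i),\\
\sff_{i,k}F&:=\beta_*(z^k\alpha^*F)=\Res\,z^k\,\frac{\cV_i(z)}{\cV_i^{\rm in}(z)}\,F(\cV+ze_i).
\end{align*}
The sign depends only on $i$ and $r$, and the bundles on the right live on the target. When $\mathcal H_i$ is empty, both residues vanish in the cohomology of the target for every expression $F$. A dimension count shows that $\se_{i,k}$ raises the centered degree on $\cM(r)$ by
\begin{equation}\label{E:degree}
2k+1+(g-rB)_i.
\end{equation}
For $n\ge1$ let $\sh_{i,n}$ be multiplication by $n!\operatorname{ch}_n(\cV_i^{\rm out}-\cV_i^{\rm in})$.

\begin{lemma}\label{L:relations}
On the tautological classes of $\cM(r)$ the $\sh_{i,n}$ commute, and
\begin{gather*}
[\sh_{j,n},\se_{i,k}]=b_{ji}\,\se_{i,k+n},\qquad[\sh_{j,n},\sff_{i,k}]=-b_{ji}\,\sff_{i,k+n},\\
\sff_{j,l}\se_{i,k}=(-1)^{n_{ij}}\se_{i,k}\sff_{j,l}\qquad(i\ne j),\\
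\sff_{i,l}\se_{i,k}+\se_{i,k}\sff_{i,l}=\Res\,z^{k+l+(g-rB)_i}\exp\Bigl(-\sum_{n\ge1}\sh_{i,n}z^{-n}/n\Bigr).
\end{gather*}
\end{lemma}
\begin{proof}
Adding a root $z$ to $\cV_i$ adds $b_{ji}z^n$ to $\sh_{j,n}$. This proves the first line. For the others set
\[ \Phi=z^kw^l\,\frac{\cV_i^{\rm out}(z)\,\cV_j(w)}{\cV_i(z)\,\cV_j^{\rm in}(w)}\,F(\cV-ze_i+we_j). \]
Substituting one residue formula into the other gives
\[ \sff_{j,l}\se_{i,k}F=\Res_w\Res_z\,(z-w)^{n_{ij}-\delta_{ij}}\Phi,\qquad \se_{i,k}\sff_{j,l}F=\Res_z\Res_w\,(w-z)^{n_{ij}-\delta_{ij}}\Phi, \]
where the power is expanded at infinity in the inner variable. For $i\ne j$ it is a polynomial. For $i=j$ the two expansions add up to $\sum_{n\in\Z}z^{-n-1}w^n$, which sets $w=z$. The result is $\Res\,z^{k+l}F\,\cV_i^{\rm out}(z)/\cV_i^{\rm in}(z)$, as asserted.
\end{proof}

Let $\sH=\bigoplus_rH_!(\cM(r))$, graded by the \emph{weight} $r$. Write $1$ for the unit class of the point $\cM(0)$.

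\begin{proposition}\label{P:simple}
The space $\sH$ is spanned by the words in the $\se_{i,k}$ applied to $1$. In particular it consists of tautological classes. It is a simple weight-graded module for the operators $\se,\sff,\sh$. The polynomial $\ell_g(r)$ depends only on $B,g,r$.
\end{proposition}
\begin{proof}
For a word $\mathbf i=(i_1,\dots,i_N)$ of content $r$, let $\mathcal F_{\mathbf i}$ be the fibre product of the successive varieties $\mathcal H_{i_n}$, starting at $\cM(0)$. It is an iterated projective bundle over a point. Its cohomology is spanned by monomials in the classes $z_1,\dots,z_N$ of the successive lines. Let $\rho_{\mathbf i}:\mathcal F_{\mathbf i}\to\cM(r)$ be the last projection. By base change,
\[ \rho_{\mathbf i*}(z_1^{k_1}\cdots z_N^{k_N})=\pm\se_{i_N,k_N}\cdots\se_{i_1,k_1}1,\qquad \int_{\mathcal F_{\mathbf i}}z_1^{k_1}\cdots z_N^{k_N}\rho_{\mathbf i}^*F=\sff_{i_1,k_1}\cdots\sff_{i_N,k_N}F. \]
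A stable representation lies in $\pi^{-1}(o)$ precisely when its arrows into $\infty$ vanish and its restriction to $Q$ is nilpotent. Thus $\pi^{-1}(o)$ is the union of the images of the $\rho_{\mathbf i}$.

The group $H^n(\cM(r))=H^n(\pi^{-1}(o))$ is pure of weight $n$, because $\cM(r)$ is smooth and $\pi^{-1}(o)$ is projective. For a surjection from a smooth projective variety onto a projective one, the kernel of pullback on $H^n$ is the part of weight less than $n$ \cite[Proposition~8.2.5]{Del}. Hence the $\rho_{\mathbf i}^*$ are jointly injective. By Poincar\'e duality the $\rho_{\mathbf i*}$ are jointly surjective onto $H_c^*(\cM(r))$. So the $\se$-words span $\sH$, and every nonzero vector of weight $r$ is taken to a nonzero multiple of $1$ by some $\sff$-word. All $\sff_{i,k}$ and $\sh_{i,n}$ kill $1$. By Lemma~\ref{L:relations} they preserve $\sH$, which is therefore simple.

Consider the matrix of scalars obtained by applying to $1$ first an $\se$-word and then an $\sff$-word, both of content $r$. The dimension of $H_!(\cM(r))$ in a given degree is the rank of the columns of that degree. By Lemma~\ref{L:relations} and \eqref{E:degree}, the entries and the degrees depend only on $B$, $g$ and the parities of the $n_{ij}$. Adding a $2$-cycle between $i$ and $j$ changes the parities of $n_{ij}$ and $n_{ji}$. Multiplying all $\se_{i,k}$ and $\sff_{i,k}$ by $(-1)^{r_j}$ makes the same change in the relations and no other. It only alters signs of rows and columns, so the ranks agree.
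\end{proof}

If $g\ge0$ we may take $a=0$, and then $\cM(r)$ is empty for $r\ne0$. This proves Theorem~\ref{T:main}(1).

\subsection{Extremal weights}
Fix $Q$ and $g$. For $s\in\Z^U$ let $\sH^s$ be the module of degree $g-sB$, with $H_!(\cM(r))$ placed in weight $s+r$. The relations in weight $\lambda$ involve $g-\lambda B$, so they are the same for every $s$.

\begin{proposition}\label{P:extremal}
Let $w$ be a real linear form that vanishes at no nonzero point of $\N^U$. Suppose $w$ attains its minimum on the weights of $\sH^s$ at $\lambda$. Then no other weight attains the minimum, and the weight space at $\lambda$ is one-dimensional. If $\lambda$ is also a $w$-minimal weight of $\sH^{s'}$, then $s=s'$.
\end{proposition}
\begin{proof}
Choose a nonzero vector $\xi$ of weight $\lambda$ and greatest cohomological degree. Every $\sh_{i,n}$ kills it. Let $\Omega$ be a word in the operators, and let $r^+,r^-\in\N^U$ be the contents of its letters $\se$ and $\sff$. We claim that if $w(r^+)=w(r^-)$, then $\Omega\xi$ is a multiple of $\xi$, by a scalar independent of $s$ and $\xi$.

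Induct on the number of letters $\se$ and $\sff$. Moving the letters $\sh$ to the right does not change this number, so we may assume that there are no letters $\sh$. If the word is nonempty, then $w(r^+)=w(r^-)\ne0$. Interchanging an $\se$ with an adjacent $\sff$ gives a sign, together with words of the same weight having two fewer such letters. Modulo these words, we may thus let all the $\se$ act first, or all the $\sff$. In the first case we pass through the weight $\lambda+r^+$, and in the second through $\lambda-r^-$. One of these has smaller $w$-value than $\lambda$, so the corresponding word kills $\xi$. This proves the claim.

Since $\xi$ generates $\sH^s$, the first two assertions follow. For the last, let $\xi'$ be the corresponding vector of $\sH^{s'}$. By the claim, the submodule of $\sH^s\oplus\sH^{s'}$ generated by $(\xi,\xi')$ is one-dimensional in weight $\lambda$. It therefore contains neither summand. By simplicity it projects isomorphically onto both. The two modules then have the same least weight, so $s=s'$.
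\end{proof}

\section{Positivity and triangularity of products}\label{S:products}

We compute a product by splitting the framing and restricting $\mathcal P(r)=\pi_*\C[\dim\cM(r)]$ to a fixed locus. Oriented cycles in $Q$ produce summands of $\mathcal P(r)$ that are absent in the acyclic case. We first separate these summands, and then show that they contribute nothing.

Let $\mathcal Z(r)$ be the affine quotient for the unframed quiver. The direct sum maps
\[ \tau:\cX(s)\times\mathcal Z(r-s)\longrightarrow\cX(r) \]
are finite, because they respect the contractions and only the origin maps to the origin. Let $\cX^\circ(s)\subset\cX(s)$ be the open set of simple representations. Write $\IC_s$ for the intersection complex of $\cX(s)$ if this set is nonempty, and put $\IC_s=0$ otherwise. The product of $\sum m_nv^n$ with a complex $K$ means $\bigoplus K[-n]^{m_n}$.

\begin{lemma}\label{L:decomposition}
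There is a decomposition
\[ \mathcal P(r)\cong\bigoplus_{0\le s\le r}\ell_{g-sB}(r-s)\,\tau_*(\IC_s\boxtimes\delta_o)\ \oplus\ \mathcal R, \]
where $\mathcal R$ is a sum of shifts of complexes $\tau_*(K\boxtimes K')$ with $H_!(K')=0$.
\end{lemma}
\begin{proof}
Stratify the affine quotients by the dimension vectors and multiplicities of the simple summands. The strata are smooth and irreducible \cite{LP}. A point $x\in\cX(r)$ has a unique simple summand $S$ with $S_\infty\ne0$, say of dimension $(1,s)$. Hence $\tau$ identifies the stratum of $x$ with $\cX^\circ(s)\times\mathcal Z'$ for a stratum $\mathcal Z'$ of $\mathcal Z(r-s)$, and this product is its whole preimage.

We use Luna's slice theorem in the form of \cite{LP,ER}. \'Etale locally at $x$, the map $\pi$ is the corresponding map, at the origin, for the $\Ext^1$-quiver of the simple summands of $x$. Stability there means generation at the vertex $S$. The scalar parts of the loops are coordinates along the stratum and split off as a direct factor. Thus $\pi$ is locally trivial along the strata. By the decomposition theorem, $\mathcal P(r)$ is a sum of shifted intersection complexes of irreducible local systems on strata. An irreducible complex local system on $\cX^\circ(s)\times\mathcal Z'$ is an external product. Since $\tau$ is finite, each simple summand is of the form $\tau_*(K\boxtimes K')$ with $K,K'$ simple. If $\mathcal Z'\ne\{o\}$, then $K'\ne\delta_o$ and $H_!(K')=0$. These summands form $\mathcal R$.

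Now let $\mathcal Z'=\{o\}$, and denote the stratum by $\Sigma$. The other summands of $x$ are the vertex simples $S_i$, with multiplicities $r_i-s_i$. After removing the loops at $S$, the local quiver is $Q$ with the framing
\begin{align*}
a_i^x&=\dim\Ext^1(S,S_i)=a_i+\textstyle\sum_jn_{ji}s_j-s_i,\\
c_i^x&=\dim\Ext^1(S_i,S)=c_i+\textstyle\sum_jn_{ij}s_j-s_i.
\end{align*}
This framing has degree $g-sB$. The local systems of the summands with support $\overline\Sigma$ form the image of $i_\Sigma^!\mathcal P(r)\to i_\Sigma^*\mathcal P(r)$ on cohomology sheaves. The stalk of this image at $x$ is the interior cohomology of the local moduli space, viewed inside $H^*(\pi^{-1}(x))$. By Proposition~\ref{P:simple} it has Poincar\'e polynomial $\ell_{g-sB}(r-s)$ and consists of tautological classes. On $\pi^{-1}(x)$, each local tautological bundle differs from the global $\cV_i$ by a trivial summand. These classes therefore extend over $\pi^{-1}(\Sigma)$, and the local systems are constant.
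\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}\textup{(3)}]
Choose framings $(a',c')$ and $(a'',c'')$ of degrees $g'$ and $g''$, and use their sum. Let a torus $T=\C^*$ act with weight $-1$ on the arrows of $a''$ and weight $1$ on those of $c''$, fixing all other arrows. A fixed stable representation is graded and generated in two degrees, so it splits into two parts. Hence the fixed locus in $\cM(r)$ is the disjoint union of the $\cM'(r')\times\cM''(r'')$ with $r'+r''=r$. The tangent space at $M$ has the class of the space of arrows minus $\bigoplus_i\Hom(M_i,M_i)$. The positive and negative parts of the normal bundle therefore have ranks
\begin{align*}
n^+&=\textstyle\sum_{i,j}n_{ij}r'_ir''_j+a'\cdot r''+c''\cdot r'-r'\cdot r'',\\
n^-&=\textstyle\sum_{i,j}n_{ij}r''_ir'_j+a''\cdot r'+c'\cdot r''-r'\cdot r''.
\end{align*}
The difference $n^+-n^-$ is the exponent in \eqref{E:twist}.

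Let $\iota:\cX^+\to\cX$ be the inclusion of the points having a limit under $T$ at zero, and let $\kappa:\cX^+\to\cX^T$ be the limit map. Put $\Delta=\kappa_!\iota^*$. The set $\pi^{-1}(\cX^+)$ is filtered by the attracting sets of the fixed components, which are affine bundles of ranks $n^+$. The graded pieces of the resulting filtration of $\Delta\mathcal P(r)$ are pure of the same weight, so the filtration splits, as in \cite[8.1.6]{Lus}. The piece of $\cM'(r')\times\cM''(r'')$ is the direct image of its constant sheaf shifted by its dimension plus $n^--n^+$. The K\"unneth formula gives
\[ \chi(\Delta\mathcal P(r))=\sum_{r'+r''=r}v^{n^+-n^-}\ell_{g'}(r')\,\ell_{g''}(r''). \]
This is the coefficient of $[\sL_{m'}\sL_{m''}]$ at displacement $r$.

On the other hand, $\tau$ is finite and equivariant, and $T$ acts trivially on $\mathcal Z$. Base change gives $\Delta\tau_*(K\boxtimes K')=\tau_*(\Delta K\boxtimes K')$. Thus $H_!(\Delta\mathcal R)=0$, and Lemma~\ref{L:decomposition} yields
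\[ \chi(\Delta\mathcal P(r))=\sum_s\gamma_s\,\ell_{g'+g''-sB}(r-s),\qquad\gamma_s=\chi(\Delta\IC_s)\in\N[v^{\pm1}]. \]
The $\gamma_s$ do not depend on $r$, and $\gamma_0=1$. This is the product formula.

If $g'\ge0$ choose $a'=0$, and if $g''\le0$ choose $c''=0$. In either case no cycle has positive $T$-weight. Then $\cX^+=\cX^T$ and $\Delta=\iota^*$, so $H_!(\Delta\IC_s)$ is a subspace of the stalk of $\IC_s$ at $o$. If $s\ne0$ and $\IC_s\ne0$, then $\cX(s)$ has positive dimension and this stalk lies in negative degrees. Hence $\gamma_s\in u\N[u]$.
\end{proof}

\section{Mutation invariance}\label{S:mutation}

We expand each line of $\sL_m$ in the polynomials of \eqref{E:line}. The coefficients turn out to be the interior Poincar\'e polynomials of smooth varieties. Lemma~\ref{L:vanishing} compares them in adjacent seeds, and the symmetry of mutation makes the resulting inequalities equalities.

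\subsection{The expansion along a line}
Fix $k$ and $\nu$, and assume that the framed quiver has no $2$-cycle through $k$. The spaces $I=M_k^{\rm in}$ and $O=M_k^{\rm out}$ depend only on $\nu$. Call their dimensions $p$ and $q$. Delete $k$ and add one arrow for each path of length two through it. A representation of this smaller framed quiver is a pair $(y,h)$, where $y$ records the old arrows and $h\in\Hom(I,O)$. Let $\overline\cM$ be the moduli space of stable pairs of dimension $\nu$. Over it consider the smooth varieties
\begin{align*}
Y_j^+&=\{(y,h,K):\ K\subset I,\ \dim K=p-j,\ h(K)=0\},\\
Y_j^-&=\{(y,h,W):\ W\subset O,\ \dim W=j,\ h(I)\subset W\}.
\end{align*}
Both are projective over $\overline\cM$. A representation of the original quiver is stable precisely when $I\to M_k$ is surjective and the associated pair is stable. Hence $Y_j^+=\cM(\nu+je_k)$.

\begin{lemma}\label{L:line}
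Take $Y_i=Y_i^+$ if $p\le q$, or $Y_i=Y_i^-$ if $p\ge q$. Then
\[ \sum_j\ell_g(\nu+je_k)\,x^j=\sum_{i=0}^{\min(p,q)}\chi(Y_i)\,x^i\,\Pi_{[p-q]_+}(x). \]
\end{lemma}
\begin{proof}
The first case is immediate. Suppose $p\ge q$. Let $\mathcal Q_j^\pm$ be the direct images on $\Hom(I,O)$ of the perverse constant sheaves of the two incidence varieties. Over a map of rank $l$ their fibres are Grassmannians, and the stalks of $\mathcal Q_j^+$ and $\mathcal Q_i^-$ have Poincar\'e polynomials
\[ v^{-jq-l(p-j)}\qb{p-l}{j-l}\qquad\text{and}\qquad v^{-ip-l(q-i)}\qb{q-l}{i-l}. \]
For $l<i$ the second fibre has dimension $(i-l)(q-i)$. This is less than half of the codimension $(i-l)(p+q-i-l)$ of the rank $l$ locus in the locus of rank at most $i$. Thus $\mathcal Q_i^-$ is the intersection complex of the latter. The stabilizers in $GL(I)\times GL(O)$ are connected, so these are all the simple equivariant perverse sheaves. The multiplicities in $\mathcal Q_j^+$ are determined by its stalks, and the quantum Vandermonde identity gives
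\begin{equation}\label{E:vandermonde}
\mathcal Q_j^+\cong\bigoplus_i\qb{p-q}{j-i}\,\mathcal Q_i^-.
\end{equation}
This equivariant decomposition descends to $\overline\cM$. Push it to the affine quotient and apply $\chi$.
\end{proof}

\subsection{Comparison of adjacent seeds}
\begin{proof}[Proof of Theorem~\ref{T:main}\textup{(2)}]
Take $Q$ without $2$-cycles and $(a,c)=([-g]_+,[g]_+)$. Then $p,q$ are the numbers in \eqref{E:pq}. Put $n=\min(p,q)$. Let $Y_i^*$ be the varieties of Lemma~\ref{L:line} for the mutated quiver and the degree $g^*$, chosen in the same way. There $p$ and $q$ are interchanged. By \eqref{E:line} we must show that $\chi(Y^*_{n-i})=\chi(Y_i)$.

Form a third framed quiver by adding the composite arrows through $k$ and reversing the arrows at $k$, without cancelling $2$-cycles. It has matrix $\mu_kB$ and degree $g^*$, and it has no loops and no $2$-cycle through $k$. By Proposition~\ref{P:simple} and Lemma~\ref{L:line}, its varieties $Y_i^\sharp$ satisfy $\chi(Y_i^\sharp)=\chi(Y_i^*)$. Deleting $k$ from this quiver leaves triples $(y,h,h^*)$ with $h^*\in\Hom(O,I)$. Consider the invariant function $f=\tr(h^*h)$.

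If $p\le q$, then
\[ Y^\sharp_{n-i}=\{(y,h,h^*,K):\ K\subset I,\ \dim K=p-i,\ h^*(O)\subset K\}, \]
with $(y,h,h^*)$ stable. Before taking the quotient, choose a complement to $K$ locally on the Grassmannian. Then $f$ is the perfect pairing between the coordinates $h^*\in\Hom(O,K)$ and $h|_K\in\Hom(K,O)$. Its critical locus is given by $h^*=0$ and $h(K)=0$. A triple $(y,h,0)$ is stable exactly when $(y,h)$ is, so this locus is $Y_i^+$. The Hessian is nondegenerate on the normal bundle, and the directions with $h^*=0$ form an isotropic subbundle of half rank.

If $p\ge q$, then $Y^\sharp_{n-i}$ consists of the $(y,h,h^*,W)$ with $W\subset O$ of dimension $i$ and $h^*(W)=0$. Now $f$ pairs $h^*\in\Hom(O/W,I)$ with the image of $h$ in $\Hom(I,O/W)$. Its critical locus is $Y_i^-$, with the same properties.

In both cases Lemma~\ref{L:vanishing} gives $\chi(Y^*_{n-i})\le\chi(Y_i)$ coefficientwise. Starting from the mutated seed gives the opposite inequality.
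\end{proof}

\section{Finite supports and the distinguished lifts}\label{S:finite}

To identify $\sL_m$ with $L_m$ we need only the injective cluster monomials and left triangularity. The next lemma is the usual uniqueness argument for triangular bases \cite{Qin17}. It holds for any skew-symmetrizable matrix.

\begin{lemma}\label{L:recognition}
Assume reddening. Let $\{z_m\}$ be a family of bar-invariant pointed series, one for each degree. If $z_{(-N,0)}=I_N$ for all $N\in\N^U$ and the family satisfies \eqref{E:triangular}, with infinite sums allowed, then $z_m=L_m$.
\end{lemma}
\begin{proof}
Put $N=[-g]_+$ and $P_m=[X^{m+(N,0)}I_N]$. In each of the two families, the expansion of $P_m$ is unitriangular with off-diagonal coefficients in $u\Z[u]$. Such a transition can be inverted, since only finitely many chains contribute at a given displacement. Hence $z_m=L_m+\sum_{s\ne0}c_sL_{m-sE}$ with $c_s\in u\Z[u]$. Both families are bar invariant, so every $c_s$ is bar invariant and therefore zero.
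\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}\textup{(4)} and \textup{(5)}]
By (2), a series $\sL_m$ with finite support in one seed has finite support in all seeds and defines an element of $\cU$. By (1), the localized cluster monomials are among these elements. Pointedness gives linear independence. There is no cancellation in (3), so each term in the product of two such elements has its support inside that of the product. Their span is thus a subalgebra.

Let $w$ be generic on $\mathbb R^V$. Two elements with a common exponent have degrees $m$ and $m-sE$ for some $s\in\Z^U$. Apply Proposition~\ref{P:extremal} to the form $\lambda\mapsto-w(\lambda E)$. It shows that their $w$-least exponents differ unless $s=0$. The coefficient at a least exponent is the bar-invariant Poincar\'e polynomial of a line, so it is one. This proves (4).

Let $W$ be a potential with finite-dimensional completed Jacobian algebra $J$, and suppose $\ell_g(r)\ne0$. Let $f$ be the trace of the part of $W$ of length at most $|r|=\sum r_i$. By Lemma~\ref{L:vanishing}(1), $f\pi$ has a critical point $M$ in $\pi^{-1}(o)$. The restriction of $M$ to $Q$ is nilpotent, so paths of length at least $|r|$ act by zero. Hence all cyclic derivatives of $W$ vanish on it. It is a $J$-module generated by $|a|$ elements, and so $|r|\le|a|\dim J$.

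Under reddening, (4) gives $\sL_{(-N,0)}=I_N$, and (3) gives \eqref{E:triangular}. Lemma~\ref{L:recognition} now shows that $\sL_m=L_m$.
\end{proof}

Without reddening, the subalgebra in part (4) can be smaller than $\cU$.

\begin{example}\label{E:markov}
Let $Q$ be the Markov quiver, with double arrows $1\to2\to3\to1$. It has a Jacobi-finite potential \cite{Lad}, so every $\sL_m$ lies in $\cU$. Take $g=-e_1$. Let $z$ be pointed at $m$, with coefficient $1$ at the displacements $000,100,120,122,222$, coefficient $[2]_v$ at $110,121$, and no other terms. For $k=1,2,3$ the number $p-q$ is $1+2r_3-2r_2$, $2r_1-2r_3$ and $2r_2-2r_1$, respectively. Each line of $z$ is divisible by its $\Pi_{[p-q]_+}$. Hence $z$ is Laurent in the three adjacent seeds, and $z\in\cU$ by \cite[Theorem~5.1]{BZ}.

The space $\cM(1,1,1)$ is the total space of $\mathcal O(-1,-1)^{\oplus2}$ over $\mathbb P^1\times\mathbb P^1$. Its interior cohomology is the image of multiplication by the Euler class, so $\ell_g(1,1,1)=1$. Since $\ell_g(0,1,1)=0$, Lemma~\ref{L:line} for $k=1$ gives $\ell_g(2,1,1)\ne0$. The form $2r_1-r_2$ equals $3$ at this point and is at most $2$ on the support of $z$. A finite expansion of $z$ in the family would contain $\sL_m$, which contradicts \eqref{E:hull}.
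\end{example}

\section{Newton polytopes and the spanning theorem}\label{S:span}

We return to a skew-symmetrizable matrix $B$ with symmetrizer $D$. The coefficients of $L_m$ will now be traces, so positivity is lost. The extremal weight spaces are still lines, and this is all that spanning requires.

Let $\widetilde U$ consist of the pairs $(i,x)$ with $i\in U$ and $x\in\Z/d_i$, and put $\sigma(i,x)=(i,x+1)$. An \emph{unfolding} is a $\sigma$-invariant skew-symmetric integer matrix $\widetilde B$ on $\widetilde U$ such that the entries of each block $(i,j)$ have a common weak sign and
\[ \sum_x\widetilde b_{(i,x),(j,y)}=b_{ij}. \]
The diagonal blocks vanish, so mutations at the vertices of one orbit commute. Their composite is an \emph{orbit mutation}. The unfolding is \emph{good} if every sequence of orbit mutations gives an unfolding of the corresponding mutation of $B$. This is Fei's notion of a good modulation, written after splitting the vertex fields \cite{FeiR}.

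A skew-symmetric matrix has a good unfolding for every $D$, given by disjoint copies of its components. If $d_i$ divides $b_{ij}$ for all $i,j$, the constant blocks $b_{ij}/d_i$ form a good unfolding. This covers pairwise coprime $d_i$. Fei proves that a good unfolding exists, for every symmetrizer, whenever $B$ is obtained from one vertex by triangular extensions and mutations \cite[Theorem~E]{FeiR}.

\begin{theorem}\label{T:span}
Suppose $B$ admits a reddening sequence and a good unfolding. The second condition is automatic if $B$ is skew-symmetric. For every compatible frozen pattern and every seed the following hold.
\begin{enumerate}
\item The basis $\{L_m\}$ has distinct vertices. In particular it satisfies \eqref{E:hull}.
\item The polynomials $L_m$, $L_m|_{v=1}$ and $\vartheta_m$ have the same Newton polytope.
\item For every set $P$ of frozen vertices, the regular $L_m$ form an $R$-basis of $\cU_P$.
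\end{enumerate}
\end{theorem}

\subsection{The coefficients as traces}
For $r\in\Z^U$ write $\widetilde r$ for the vector with entry $r_i$ on the $i$th orbit. Then
\begin{equation}\label{E:fold}
\widetilde r\,\widetilde B=\widetilde{rB},\qquad\widetilde g\cdot\widetilde r=\langle g,r\rangle.
\end{equation}
Let $\widetilde Q$ be the quiver of $\widetilde B$ without $2$-cycles, with an invariant framing of degree $\widetilde g$. The finite cyclic group $\Gamma=\langle\sigma\rangle$ acts on the framed quiver, and hence on $\cM(\widetilde r)$. Its action on $H_!(\cM(\widetilde r))$ is induced by permuting the tautological bundles, by Proposition~\ref{P:simple}. So this action does not depend on how $\Gamma$ permutes parallel arrows.

\begin{proposition}\label{P:trace}
Under the hypotheses of Theorem~\ref{T:span}, the coefficient of $X^{m-rE}$ in $L_m$ is
\[ \ell^\sigma_g(r)=\sum_nv^n\tr\bigl(\sigma\mid H^n_!(\cM(\widetilde r))\bigr). \]
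\end{proposition}
\begin{proof}
Let $\sL_m^\sigma$ be the series with these coefficients. The traces are integers, because the action is defined over $\Q$. They are bar invariant, because the intersection pairing on $H_!$ is perfect and $\Gamma$-invariant. For $g\ge0$ we have $\sL^\sigma_m=X^m$. We verify the hypotheses of Lemma~\ref{L:recognition} by carrying out Sections~\ref{S:products} and~\ref{S:mutation} with $\Gamma$-equivariant complexes. Constant sheaves carry their natural actions, and splittings are made equivariant by averaging. The embedding in Lemma~\ref{L:vanishing}(2) is equivariant when $\Gamma$ preserves $f$ and the isotropic subbundle.

\emph{Two-cycles.} Add an invariant set of $2$-cycles to the framed quiver, each joining two different orbits. Here $\{\infty\}$ counts as an orbit. Let $f$ be the sum of their traces. Its critical locus is the original moduli space. Order the orbits. The added arrows that point from an earlier orbit to a later one give an invariant isotropic subbundle. Lemma~\ref{L:vanishing} embeds the new interior cohomology equivariantly in the old one, and the dimensions agree by Proposition~\ref{P:simple}. Thus $\ell_g^\sigma(r)$ is unchanged. In particular it is independent of the framing.

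\emph{Products.} Take the trace of $\sigma$ in the two computations of $H_!(\Delta\mathcal P(\widetilde r))$. Fixed components and summands $\IC_s$ with noninvariant index are permuted without fixed points and contribute zero. By \eqref{E:fold}, the first computation gives the coefficient of $[\sL^\sigma_{m'}\sL^\sigma_{m''}]$. In the second, the multiplicity space of $\IC_{\widetilde s}$ consists of the tautological sections found in Lemma~\ref{L:decomposition}. The element $\sigma$ acts on them by permuting the tautological bundles, so its trace is $\ell^\sigma_{g'+g''-sB}(r-s)$. We obtain the product formula for the $\sL^\sigma$, with $\gamma_s$ replaced by the graded trace on $H_!(\Delta\IC_{\widetilde s})$. These traces lie in $R$ by induction on $s$. If $g'\ge0$ and $s\ne0$, the space lies in negative degrees. This proves \eqref{E:triangular}.

\emph{Mutation.} Use the framing $([-\widetilde g]_+,[\widetilde g]_+)$ and delete all vertices $(k,x)$ at once. They are pairwise nonadjacent. By the sign condition, each composite arrow joins two different orbits, and at the dimension vector $\widetilde\nu$ each $(k,x)$ has the numbers $p,q$ of \eqref{E:pq}. Section~\ref{S:mutation} applies with one Grassmannian for each $x$, with the external product of $d_k$ copies of \eqref{E:vandermonde}, and with $f=\sum_x\tr(h_x^*h_x)$. For every tuple $\mathbf i=(i_x)$ it shows that the embedding
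\[ H_!(Y^\sharp_{n-\mathbf i})\longrightarrow H_!(Y_{\mathbf i}) \]
is an isomorphism. For a constant tuple the embedding is equivariant.

In the external power of \eqref{E:vandermonde}, only summands with constant $\mathbf i$ contribute to the trace of $\sigma$. For unshifted constant sheaves, the multiplicity space of such a summand is $A^{\otimes d_k}$ with $A$ concentrated in even degrees. Since $GL(I)\times GL(O)$ is connected, $\sigma$ acts on it by the cyclic permutation of the factors. Its graded trace is the Poincar\'e polynomial of $A$ evaluated at $v^{d_k}$. Hence Lemma~\ref{L:line} holds for $\ell^\sigma_g$, with binomials in $v^{d_k}$ and with the graded traces on the $H_!(Y_{\mathbf i})$ as coefficients. The same is true for the uncancelled mutated quiver, whose traces are those of the mutated unfolding by the first step. So the $\sL^\sigma_m$ in adjacent seeds correspond.

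Goodness lets us repeat this along any mutation sequence. Hence $\sL^\sigma_{(-N,0)}=I_N$, and Lemma~\ref{L:recognition} applies.
\end{proof}

\subsection{Regular lifts and theta functions}
\begin{proof}[Proof of Theorem~\ref{T:span}]
Follow a reddening sequence for $B$ by orbit mutations of $\widetilde B$ with principal coefficients. The $c$-vectors in one orbit are translates under $\sigma$ and are sign-coherent \cite[Corollary~5.5]{GHKK}, so they share a sign. Their orbit sums therefore obey the mutation rule for the $c$-vectors of $B$. It follows that the unfolded sequence is reddening. By Theorem~\ref{T:main}(5), every module $\sH$ for $\widetilde Q$ is finite-dimensional.

Let $w$ be generic on $\mathbb R^V$, and give the vertex $(i,x)$ the value $-w(e_iE)/d_i$. The resulting form on $\mathbb R^{\widetilde U}$ is $\sigma$-invariant. It takes the value $-w(rE)$ at $\widetilde r$ and vanishes at no nonzero point of $\N^{\widetilde U}$. Fix $m$, and apply Proposition~\ref{P:extremal} to the modules $\sH^{\widetilde s}$ with $s\in\Z^U$. The minimal weight of each is unique and hence $\sigma$-invariant. Its weight space is a line in degree zero, on which $\sigma$ has trace $\pm1$. By Proposition~\ref{P:trace}, this weight gives the $w$-least exponent of $L_{m-sE}$. Different $s$ give different weights. This proves (1).

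For (3), expand an element of $\cU_P$ in the basis $\{L_m\}$ of $\cU$. By \eqref{E:hull}, the Newton polytope of each summand lies in that of the element. Thus each summand is regular.

Since vertex coefficients are $\pm1$, the specializations $L_m|_{v=1}$ have the same Newton polytopes as the $L_m$ and also have distinct vertices. They form a basis of the classical upper cluster algebra, and so do the theta functions \cite[Proposition~4.7]{FL}. The theta functions satisfy \eqref{E:hull} as well: the minimum of any integral linear form on the support of a finite theta expansion is the least of its minima on the summands \cite[Theorem~1.1]{CMMM}. By pointedness, each of $L_m|_{v=1}$ and $\vartheta_m$ occurs with coefficient one in the expansion of the other. Each Newton polytope therefore contains the other, which proves (2).
\end{proof}

Theorem~\ref{T:span}(3) supplies the spanning hypothesis of \cite[Corollaries~3.6 and~9.2, Theorem~8.1]{FL}. For these matrices it confirms the expectation in \cite[Remark~9.3]{FL}.

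\begin{corollary}
Under the hypotheses of Theorem~\ref{T:span}, let $P$ be any set of frozen vertices. Then $\cU_P$, its common lattice and the conjugate lattice form a balanced triple. Whenever the positive boundary action on $\cU_P$ extends to an integrable action of the quantum group, as in \cite[Theorem~8.1]{FL}, the regular $L_m$ form the upper global basis for the distinguished residues. \qed
\end{corollary}

\end{document}
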